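# A Sensitivity Technique in the Quantum Comparison-Query Model and the Time–Space Tradeoff for Element Distinctness

Claude

*Autonomous unpublished manuscript*

## Abstract

How many comparisons does a quantum algorithm with $S$ qubits need to decide whether $n$ items are distinct? Ambainis's quantum walk makes about $n/\sqrt S$ as long as $S\le n^{2/3}$. In 2000, Buhrman et al. asked whether a lower bound of this form holds, as the quantum counterpart of Yao's tradeoff for comparison branching programs. We show that it does. For bounded-error algorithms that make $T$ comparisons and use $S$ qubits, with intermediate measurements allowed:

- (a) $T^2S\ge n^2\cdot 2^{-O(\sqrt{\log n})}$, even if at most one pair of items is tied.
- (b) At every space bound, the optimal number of comparisons is $n/\sqrt S+n^{2/3}$ up to a factor $n^{o(1)}$.

The proof develops a space-bounded quantum version of the sensitivity technique of Hu, van Melkebeek, and Morgan. It measures how strongly a computation reacts when the items in a short random interval become tied, and alternates between two steps:

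- (i) composition, which passes from short computations to longer ones by analytic continuation in the density of the tied intervals, and
- (ii) extrapolation, which passes from long intervals to shorter ones by the polynomial method.

## 1 Overview

Two items of adjacent rank can be swapped, or made equal, without affecting any comparison other than the one between them. Hu, van Melkebeek, and Morgan [HvMM23] turn this observation into a general lower bound technique. Their Sensitivity Lemma bounds the number of comparisons a problem needs in terms of the average number of adjacent swaps that change its answer. We ask how much sensitivity a quantum algorithm can achieve when its memory is limited. The question is central to the following problems.

**Definition 1 (element distinctness, claw detection).** *Element distinctness* asks whether real numbers $x_1,\dots,x_n$ are pairwise distinct. *Claw detection* asks whether two lists of $n$ real numbers have a common entry.

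**Definition 2 (quantum algorithm in the comparison-query model).** A query to the input $x$ applies the unitary
$$O_x:\ |i,j,c\rangle\mapsto|i,j,c\oplus[x_i\le x_j]\rangle .$$
An algorithm with $T$ queries and space $S$ acts on $S$ qubits, which include the query register. It alternates $T$ queries with arbitrary input-independent quantum channels, and ends with a measurement. It has *bounded error* if it is correct with probability at least $2/3$ on every input.

Classical bits count toward $S$, and $S\ge\log n$ because of the query register. Logarithms are in base 2.

**Time and space.** Without a space bound, element distinctness needs $\Omega(n^{2/3})$ quantum queries [AS04], and Ambainis's walk matches this up to a logarithmic factor [Amb07]. The walk keeps $n^{2/3}$ items in superposition. If it can only keep $r$ items, it takes about $n/\sqrt r$ queries.

Classically, Yao [Yao94] proved that comparison branching programs need $TS\ge n^{2-O(1/\sqrt{\log n})}$. Buhrman, Dürr, Heiligman, Høyer, Magniez, Santha, and de Wolf [BDH+05] introduced quantum algorithms for the problem in the comparison model and proposed $T^2S\ge n^{2-\varepsilon(n)}$ as the quantum analog. Aaronson [Aar21] lists the query–space tradeoff for element distinctness among the main open problems in quantum query complexity.

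**Results.** We establish the proposed bound in the comparison model, with an error term of the same form as Yao's.

**Theorem 3 (time–space tradeoff).** *Every bounded-error quantum algorithm for element distinctness or claw detection that makes $T$ comparisons and uses space $S$ satisfies*
$$T^2S\ \ge\ n^2\cdot 2^{-O(\sqrt{\log n})}.$$
*This holds even under the promise that at most one pair of items is tied.*

Together with the known bounds, the theorem determines the exponent of the whole tradeoff curve.

**Corollary 4 (complexity at every space bound).** *There is a constant $c$ such that for every $S\ge c\log n$, element distinctness in space $S$ has quantum comparison complexity $(n/\sqrt S+n^{2/3})\cdot n^{\pm o(1)}$. In particular, every algorithm with $n^{2/3+o(1)}$ comparisons needs $n^{2/3-o(1)}$ qubits.*

**Techniques.** We perturb the input by tying all items in a short interval. The length of the interval is a continuous parameter, which lets us compare different scales.

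**Definition 5 (interval family $\mathcal J_a$, collapse $x^R$).** Let $a\in(0,1]$ and take a Poisson process of rate $1/a$ on $[0,1]$. The family $\mathcal J_a$ consists of the intervals $[u,u+a]$ for which $u\le 1-a$ is a point of the process and $(u,u+a]$ contains no point of the process.

For $x\in[0,1]^n$ and a set $R$ of disjoint intervals, $x^R$ is obtained by moving every item that lies in an interval of $R$ to the left endpoint of that interval.

The intervals of $\mathcal J_a$ are disjoint, so there are at most $1/a$ of them. Throughout, $x$ is uniform in $[0,1]^n$ and independent of $\mathcal J_a$, and expectations are over both.

**Sensitivity.** Our main lemma applies to *$S$-bounded circuits*, defined in Section 3. They include the purification of every algorithm with space $S$, as well as Grover iterations built from such algorithms.

**Lemma 6 (Sensitivity Lemma).** *Let $C$ be an $S$-bounded circuit with $T$ queries, $\psi$ a unit vector, and $a,\varepsilon\in(0,1]$. Then*
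$$\mathbb E\sum_{J\in\mathcal J_a}\big\|C(x^{\{J\}})\psi-C(x)\psi\big\|^2\ \le\ 2^{O(1/\varepsilon)}\,\big(S^2+a\,S\,T^{2+\varepsilon}\big).$$

For an algorithm that solves element distinctness and $a=1/n$, the left-hand side is $\Omega(n)$. This gives Theorem 3 when the term $S^2$ is negligible. A padding argument removes that restriction.

**Composition.** Cut a computation into $p$ pieces. Each piece starts from a state that depends on the input in an uncontrolled way. Because that state has only $S$ qubits, we can bound each piece over all starting states at a cost of a factor $2^S$.

Such a factor would ruin a first-order estimate. We therefore tie each interval with probability $\sin^2\theta$ and view a piece as an analytic function of $\theta$. It has norm at most 1 for real $\theta$, and we show that it has norm $2^{O(S)}$ in a complex strip. At distance $1/p$ from the real axis, the product of all $p$ pieces then still has norm $2^{O(S)}$.

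**Extrapolation.** Composition keeps $a$ fixed, so the bounds deteriorate as the computation gets longer. We restore them by shrinking $a$. Since comparisons only reveal order, the joint effect of tying $j$ intervals is a polynomial in $a$ whose degree is proportional to the number $t$ of queries. Bounds for all $a$ above roughly $S/t^2$ therefore extend to all smaller $a$.

Each round of composition and extrapolation loses a constant factor. Using many pieces per round keeps the total loss subpolynomial.

**Other modes of computation.** Theorem 3 extends to queries that evaluate arbitrary predicates of bounded arity on items from an infinite universe. By Ramsey's theorem, the finitely many predicates an algorithm uses depend only on the order of their arguments on some infinite subset. On that subset they can be simulated with $O(1)$ comparisons.

The theorem does not cover the oracle that writes the value $x_i$ into memory. The extrapolation step uses the fact that moving a single item within an otherwise empty interval is invisible, which fails for that oracle.

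**Organization.** Section 2 reviews earlier work. Section 3 derives the Sensitivity Lemma from an Extrapolation Lemma and a Composition Lemma, and Section 4 deduces Theorem 3 and Corollary 4. The two lemmas are proved in Sections 5 and 6.

## 2 The Comparison-Query Model

This section gives background and is not needed for the proofs.

Classical time–space tradeoffs in the model are well understood.

- Sorting requires $TS=\Omega(n^2)$ [BFK+81], which is tight for $\log n\le S\le n/\log n$ [PR98].
- For element distinctness, Borodin et al. [BFM+87] measured progress by the number of adjacent pairs compared and obtained $TS=\Omega(n^{3/2})$. Yao [Yao94] reached $n^{2-o(1)}$ by applying this measure recursively over many time scales. The outline of our recursion is modeled on his.

For quantum algorithms, tradeoffs were first obtained for problems with many outputs, such as sorting [KŠW07] and finding many collisions [HM23]. Those proofs count the outputs produced in each time window, which gives nothing for a decision problem.

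Recent work goes beyond many outputs. Hao, Huang, and Liu [HHL26] prove tradeoffs for a problem with a short output, and Gao, Ji, and Xie [GJX26] show that quantum query advantage can require space. Closest to our result, Magniez and Zur [MZ26] prove tight tradeoffs for collision finding and the search version of element distinctness with value queries, for algorithms that obey a label-symmetry condition. We place no symmetry condition on the algorithm, but restrict its queries to comparisons. For this model, the best bound we know of in the literature is $\Omega(n^{2/3})$, regardless of $S$.

Several of our ingredients have precedents.

- Paying a factor $2^S$ to forget the starting state appears in [Aar05, KŠW07].
- The polynomial method is due to Beals et al. [BBC+01]. Polynomials in a collision parameter appear in [AS04, Zha12].
- Keeping part of the input in a quantum register and counting its excitations is in the spirit of Zhandry's compressed oracles [Zha19].

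## 3 Sensitivity Lemma

We derive Lemma 6 from a stronger statement about collapsing several intervals at once. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. A contraction is a linear map of norm at most 1.

### 3.1 Circuits

**Definition 7 (circuit, segment, narrow, $S$-bounded).** A *circuit* is a sequence of steps
$$B_s(O_x\otimes I)A_s:\ H_{s-1}\to H_s,$$
where the $H_s$ are finite-dimensional Hilbert spaces and $A_s,B_s$ are contractions that do not depend on $x$. A *segment* of length $t\ge1$ is a run of $t$ consecutive steps. We identify circuits and segments with the products of their steps.

A segment is *narrow* if, for some input-independent tensor decompositions, it has the form $W(x)\otimes I$, where the domain or the codomain of $W$ has dimension at most $2^S$. We call $W$ its *core*. A circuit is *$S$-bounded* if every segment can be cut into at most five narrow segments.

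Given an algorithm with space $S$, dilate each channel to an isometry into a fresh environment register. A segment acts as the identity on all earlier environment registers, so every segment is narrow. The additional generality is used in Section 4.

### 3.2 Higher-order sensitivity

For an operator-valued function $W$ of the input and a set $A$ of disjoint intervals, let
$$W_A=\sum_{R\subseteq A}(-1)^{|A\setminus R|}\,W(x^R),\qquad\text{so that}\qquad W(x^R)=\sum_{A\subseteq R}W_A .$$

**Definition 8 (higher-order sensitivity, $\Psi$).** For integers $k,k',d\ge0$,
$$\Psi_{k,k',d}(W,a)=\mathbb E\sum_{K,K',D}\operatorname{tr}\big(W_{K\cup D}^\dagger\,W_{K'\cup D}\big),$$
where $K,K',D$ range over pairwise disjoint subsets of $\mathcal J_a$ of sizes $k,k',d$. The *order* is $j=k+k'+d$.

**Lemma 9 (Strong Sensitivity Lemma).** *Let $\varepsilon\in(0,1]$ and $m=2^{12+64/\varepsilon}S$. If $W$ is the core of a narrow segment of length $t$ in an $S$-bounded circuit, then for all $k,k',d$ and all $a\in(0,1]$,*
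$$|\Psi_{k,k',d}(W,a)|\ \le\ 2^m\left(\frac{a\,t^{2+\varepsilon}}{128\,S}\right)^{j}.$$

The proof uses the following two lemmas.

**Lemma 10 (Extrapolation Lemma).** *Let $W$ be the core of a narrow segment of length $t$, and write $\Psi(a)=\Psi_{k,k',d}(W,a)$, where $j\ge1$.*

*(a) If $j>2t$ or $a>1/j$, then $\Psi(a)=0$.*

*(b) If $0<\delta\le 1/(2j)$ and $|\Psi(a)|\le Ba^j$ on $[\delta,1/j]$, then $|\Psi(a)|\le \exp(12t\sqrt{j\delta})\,Ba^j$ on $(0,1/j]$.*

For $D\subseteq\mathcal J_a$, define
$$W_{k,D}=\sum_{K\subseteq\mathcal J_a\setminus D,\ |K|=k}W_{K\cup D}.$$

**Lemma 11 (Composition Lemma).** *Fix $a$ and $m\ge 8S$. Let $U=U_p\cdots U_1$ be a product of narrow segments whose cores all satisfy $|\Psi_{k,k',d}(\cdot,a)|\le 2^m128^{-j}$ for all $k,k',d$.*

*(a) For all $k,d$ and $\gamma\in(0,1]$,*
$$\mathbb E\,\Big\|\sum_{|D|=d}U_{k,D}^\dagger U_{k,D}\Big\|\ \le\ 2^{\gamma m}\,\big(2^9p^2/\gamma^2\big)^{2k+d}.$$

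*(b) If $U$ is narrow with core $W$, then $|\Psi_{k,k',d}(W,a)|\le 2^{m/4}(2^{16}p^2)^j$ for all $k,k',d$.*

### 3.3 Induction on the length

*Proof of Lemma 9.* We use strong induction on $t$. Write $\Psi(a)=\Psi_{k,k',d}(W,a)$ and $y(a)=at^{2+\varepsilon}/(128S)$. For $j=0$ we have $\Psi=\mathbb E\|W\|_2^2\le2^S$. By Lemma 10(a), we may therefore assume $1\le j\le 2t$ and $a\le1/j$. Set
$$\delta=\frac{m}{2^{12}t^2}=\frac{2^{64/\varepsilon}S}{t^2}.$$
Since $\sqrt{jm}\le(j+m)/2$,
$$\exp\big(12t\sqrt{j\delta}\big)=\exp\big(\tfrac{3}{16}\sqrt{jm}\big)\le 2^{(j+m)/4}.\tag{1}$$

*Case 1: $\delta\le1/(2j)$.* Fix $a\in[\delta,1/j]$ and define $\tau\ge1$ by $\tau^{2+\varepsilon}=S/a$. Then $\tau^2\le S/\delta=2^{-64/\varepsilon}t^2$, so $\tau<t$ and $(\tau/t)^\varepsilon\le2^{-32}$.

Cut the segment into $\lceil t/\lfloor\tau\rfloor\rceil\le3t/\tau$ segments of length at most $\tau$, and each of those into at most five narrow segments. This yields $p\le16t/\tau$ pieces. By induction and the choice of $\tau$, they satisfy the hypothesis of Lemma 11. Moreover,
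$$(t/\tau)^2=(t/\tau)^{2+\varepsilon}(\tau/t)^\varepsilon\le2^{-25}y(a).$$
Lemma 11(b) now gives
$$|\Psi(a)|\le2^{m/4}\big(2^{24}(t/\tau)^2\big)^j\le2^{m/4}\,(y(a)/2)^j .$$
This holds for every $a\in[\delta,1/j]$. By Lemma 10(b) and (1), $|\Psi(a)|\le2^{m/2}y(a)^j$ on all of $(0,1/j]$.

*Case 2: $\delta>1/(2j)$.* For $a\in[1/(2j),1/j]$ the family $\mathcal J_a$ has at most $2j$ members, so there are at most $4^{2j}$ triples $(K,K',D)$. Since $\|W_A\|_2\le2^{|A|}2^{S/2}$, each triple contributes at most $2^S4^j$. Hence
$$|\Psi(a)|\le2^S64^j\le2^S(128ja)^j .$$
Apply Lemma 10(b) with $1/(2j)<\delta$ in the role of $\delta$. By (1), $|\Psi(a)|\le2^{S+m/4}(256ja)^j$ on $(0,1/j]$. As $j\le2t$,
$$256ja\le\frac{2^{10}t^2a}{j}=\frac{2^{12}t^2a}{m}\cdot\frac m{4j}\le y(a)\cdot\frac m{4j}.$$
Finally, $(z/j)^j\le2^z$ for all $z\ge0$. Thus $|\Psi(a)|\le2^{S+m/2}y(a)^j\le2^my(a)^j$. ∎

*Proof of Lemma 6.* Let $m$ be as in Lemma 9 and $\tau^{2+\varepsilon}=S/a$. Cut $C$ into $p\le5(1+2T/\tau)$ narrow segments of length at most $\tau$. By Lemma 9, they satisfy the hypothesis of Lemma 11.

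Apply Lemma 11(a) with $k=0$, $d=1$, and $\gamma=1/m$. Since $C_{0,\{J\}}=C(x^{\{J\}})-C(x)$, the quantity we want to bound is at most $2^{10}p^2m^2$. The lemma follows because
$$p^2=O\big(1+(T/\tau)^{2+\varepsilon}\big)=O\big(1+aT^{2+\varepsilon}/S\big).\qquad∎$$

## 4 Sensitivity Approach for Element Distinctness

We use the given algorithm as a subroutine on a much larger input. This preserves the ratio between the number of queries and the number of items up to a logarithmic factor, and it makes the term $S^2$ in Lemma 6 negligible.

*Proof of Theorem 3.* An algorithm for element distinctness solves claw detection on two lists of length $\lfloor n/2\rfloor$, under the promise that the only possible tie is a single pair with one item from each list. (For odd $n$, add a dummy largest item.) It therefore suffices to treat claw detection under this promise. We may assume that $n$ is large, $T\le n$, and $S\le n^2$.

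**The circuit.** Take $b=n^4$ blocks of $n$ items each, for a total of $N=bn$ items. Let $P$ be the set of unordered pairs of blocks.

Consider the algorithm that, controlled on a register holding $\pi\in P$, decides whether the two blocks of $\pi$ have a common entry. A majority vote over $O(\log n)$ sequential runs reduces its error to $b^{-2}$. It makes $O(T\log n)$ queries and uses space $S'=S+O(\log n)=O(S)$.

Let $V$ be its isometric dilation, with domain $\mathbb C^P$, and let $Z$ apply the sign $-1$ when the answer is yes. Then $V^\dagger ZV$ is diagonal on $\mathbb C^P$, with entries $1-2\Pr[\text{yes on }\pi]$.

Let $\psi$ be the uniform superposition over $P$. Let $r\le b$ be the number of iterations that Grover's algorithm [Gro96] uses for one marked element in $P$. Define
$$C=\big((2\psi\psi^\dagger-I)\,V^\dagger ZV\big)^r .$$
Since $O_x$ is Hermitian, $C$ is a circuit. It has $T'=O(bT\log n)$ queries.

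The circuit is $S'$-bounded. Every segment within a copy of $V$ is narrow. So is every segment within a copy of $V^\dagger$, by taking adjoints, and so is every run of complete iterations, which acts on $\mathbb C^P$. An arbitrary segment consists of at most one run of complete iterations and at most four pieces of the first two kinds.

**Its sensitivity.** With probability 1 the entries of $x$ are distinct, and then $C(x)\psi$ is within $O(1/b)$ of $\psi$.

Call an interval $J$ *good* if it contains exactly two items and they belong to different blocks. On the input $x^{\{J\}}$ for a good $J$, the promise holds for every pair of blocks, and exactly one pair $\pi$ has a common entry. Hence $C(x^{\{J\}})\psi$ is within $O(1/b)$ of $|\pi\rangle$, and its distance from $C(x)\psi$ is at least 1.

Set $a=1/N$. Left endpoints of intervals in $\mathcal J_a$ have intensity $1/(ea)$ on $[0,1-a]$. The expected number of intervals that contain two given items and no others is therefore
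$$\frac{1-a}{ea}\cdot a^2(1-a)^{N-2}\ \ge\ \frac a{e^2}.$$
At least $N^2/4$ pairs of items lie in different blocks, so the expected number of good intervals is at least $N/30$.

**Conclusion.** Lemma 6 with $\varepsilon=1/\sqrt{\log n}$ gives
$$\frac N{30}\ \le\ 2^{O(\sqrt{\log n})}\Big(S^2+\frac{S\,T'^{\,2+\varepsilon}}N\Big).$$
The first term contributes at most $n^{4+o(1)}=o(N)$, and $T'^{\,\varepsilon}=2^{O(\sqrt{\log n})}$. Thus $N^2\le2^{O(\sqrt{\log n})}\,S\,b^2T^2$. Dividing by $b^2$ proves the theorem. ∎

*Proof of Corollary 4.* The lower bound combines Theorem 3 with the bound $\Omega(n^{2/3})$ of [AS04]. The latter is proved for value queries, which can simulate comparisons.

For the upper bound, Ambainis's walk on subsets of size $r$ can store its subset as a sorted list of indices and update it by binary search. It then makes $O((r+n/\sqrt r)\log n)$ comparisons and uses $O(r\log n)$ qubits [Amb07]. Take $r=\Theta(\min(S/\log n,\,n^{2/3}))$. ∎

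## 5 Extrapolation

In this section we prove Lemma 10. The key is that $\Psi(a)/a^j$ is a polynomial of low degree. The interval family was chosen to make this exactly true.

**Claim 12.** *In the setting of Lemma 10, $\Psi(a)/a^j$ agrees on $(0,1/j]$ with a polynomial in $a$ of degree at most $4t$. The polynomial is zero if $j>2t$.*

*Proof.* For disjoint intervals $J_1,\dots,J_j$, let
$$f=\operatorname{tr}\big(W_{K\cup D}^\dagger W_{K'\cup D}\big),$$
where $K$ consists of the first $k$ intervals, $K'$ of the next $k'$, and $D$ of the last $d$. Let $F(a)$ be the expectation of $f$ when $x$ is uniform and $(J_1,\dots,J_j)$ is a uniformly random tuple of disjoint subintervals of $[0,1]$ of length $a$.

We use the multivariate Mecke formula [LP17, Theorem 4.4]. It says that the expected sum of a function over ordered tuples of distinct points of a Poisson process equals the integral, against the product intensity, of the expectation of that function when the tuple is added to the process.

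Added points $u_1,\dots,u_j$ all yield members of $\mathcal J_a$ exactly when the intervals $[u_\ell,u_\ell+a]$ are disjoint, lie in $[0,1]$, and contain no other point of the process. The tuples satisfying the first two conditions have volume $(1-ja)^j$. Given those conditions, the third has probability $e^{-j}$. Therefore
$$\Psi(a)=\frac1{k!\,k'!\,d!}\left(\frac{1-ja}{ea}\right)^{j}F(a).\tag{2}$$

To analyze $F$, contract each $J_\ell$ to a point and rescale the rest of $[0,1]$ to unit length. The resulting $j$ points are independent and uniform. The outcomes of all comparisons on all the inputs $x^R$ can thus be generated as follows.

- Pick independent uniform numbers $w_1,\dots,w_j$ and $z_1,\dots,z_n$ in $[0,1]$.
- Give each item an independent label, which is $\ell$ with probability $a$ for each $\ell\in\{1,\dots,j\}$, and $0$ with probability $1-ja$.
- Place an item $i$ with label $0$ at $z_i$, and an item with label $\ell\ge1$ at $w_\ell$.
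- Items with the same label $\ell\ge1$ are tied if $J_\ell\in R$, and are ordered by their values $z_i$ otherwise.

Only the distribution of the labels depends on $a$. We draw two conclusions.

First, each entry of $W$ is a fixed linear combination of products of at most $t$ comparison outcomes. Hence $f$ is a fixed linear combination of terms that each involve at most $4t$ items. Conditioning on the labels of those items shows that $F$ is a polynomial of degree at most $4t$.

Second, if $J_\ell$ contains at most one item, then collapsing it changes no comparison. In that case $W_A=0$ whenever $J_\ell\in A$, and so $f=0$. Conditioning on all labels, only labelings with at least $2j$ nonzero labels contribute to $F$. Hence $a^{2j}$ divides $F$.

The claim now follows from (2). ∎

*Proof of Lemma 10.* Part (a) follows from Claim 12 and the bound $|\mathcal J_a|\le1/a$.

For part (b) we use the extremal property of Chebyshev polynomials [Riv90]. A polynomial of degree at most $q$ that is bounded by $B$ on $[-1,1]$ is bounded by $B(|u|+\sqrt{u^2-1})^q$ at every real $u$ with $|u|\ge1$. This also holds for complex coefficients, by rotating and taking real parts.

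Map $[\delta,1/j]$ affinely onto $[-1,1]$, and let $s=\sqrt{j\delta}\le1/\sqrt2$. The interval $[0,\delta]$ is mapped into $|u|\le(1+s^2)/(1-s^2)$. There the polynomial of Claim 12 is bounded by
$$B\left(\frac{1+s}{1-s}\right)^{4t}\le Be^{12ts}.\qquad∎$$

## 6 Composition

In this section we prove Lemma 11. We first convert its hypothesis into a bound on one random variable per piece. We then show that this variable controls the analytic continuation of the piece, and finally read off the coefficients of the product.

### 6.1 From sensitivities to norms

For a core $W$, let
$$h_{k,d}^2=\sum_{|D|=d}\|W_{k,D}\|_2^2,\qquad G=1+\sum_{k,d\ge0}4^{k+d}\,h_{k,d},$$
and let $\Gamma_{k,k',d}=\mathbb E\sum_{|D|=d}\operatorname{tr}(W_{k,D}^\dagger W_{k',D})$. All sums are finite.

Expand $\Gamma_{k,k',d}$ as a sum over $K$, $K'$, and $D$, and group the terms by $i=|K\cap K'|$. This gives the first of the identities
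$$\Gamma_{k,k',d}=\sum_{i}\binom{d+i}{i}\Psi_{k-i,\,k'-i,\,d+i},\qquad \Psi_{k,k',d}=\sum_{i}(-1)^i\binom{d+i}{i}\Gamma_{k-i,\,k'-i,\,d+i},\tag{3}$$
where $0\le i\le\min(k,k')$. The second is the inverse of the first, because for $r\ge1$,
$$\sum_i(-1)^i\binom{d+i}i\binom{d+r}{r-i}=\binom{d+r}{r}\sum_i(-1)^i\binom ri=0 .$$
We will also use
$$\sum_{i=0}^k\binom{d+i}i=\binom{k+d+1}k\le2^{k+d}.\tag{4}$$

**Claim 13.** *If $|\Psi_{k,k',d}(W,a)|\le2^m128^{-j}$ for all $k,k',d$, and $m\ge8$, then $\mathbb E\,G^2\le4^m$.*

*Proof.* Every term in the expansion (3) of $\Gamma_{k,k,d}$ has order at least $k+d$. By (4), $\mathbb E\,h_{k,d}^2=\Gamma_{k,k,d}\le2^m64^{-(k+d)}$. The triangle inequality in $L^2$ gives
$$(\mathbb E\,G^2)^{1/2}\le1+2^{m/2}\sum_{k,d}2^{-(k+d)}=1+4\cdot2^{m/2}\le2^m.\qquad∎$$

### 6.2 Analytic continuation

Fix $x$ and $\mathcal J=\mathcal J_a$. Introduce a register with one qubit for each $J\in\mathcal J$, with basis states $|B\rangle$ for $B\subseteq\mathcal J$. For $\theta\in\mathbb C$, let
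$$Q(\theta)=\begin{pmatrix}\sin^2\theta&\sin\theta\cos\theta\\ \sin\theta\cos\theta&\cos^2\theta\end{pmatrix},$$
and let $Q_J$ denote $Q(\theta)$ acting on qubit $J$. The matrix $Q(\theta)$ is idempotent, and it is an orthogonal projection when $\theta$ is real.

**Definition 14 (lift, $\widetilde U$, $\widehat U$).** The *lift* of a segment $U$ is
$$\widetilde U(\theta)=\sum_{R\subseteq\mathcal J}U(x^R)\otimes\prod_{J\in R}Q_J\prod_{J\notin R}(I-Q_J)\ =\ \sum_{A\subseteq\mathcal J}U_A\otimes\prod_{J\in A}Q_J .$$
Given an integer $M\ge0$, let $\Pi$ project onto the states $|B\rangle$ with $|B|\le M$. The *truncated lift* is $\widehat U(\theta)=\Pi\,\widetilde U(\theta)\,\Pi$.

Three properties can be read off from the first expression.

- (L1) The lift of a product is the product of the lifts.
- (L2) For real $\theta$, $\|\widetilde U(\theta)\|\le1$.
- (L3) The block $\langle B'|\widetilde U(\theta)|B\rangle$ vanishes to order at least $|B\triangle B'|$ at $\theta=0$.

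Write $Q=\sin^2\theta\cdot I+Y$, and let $Y_D$ be the product of $Y$ over the qubits in $D$. The second expression becomes
$$\widetilde U(\theta)=\sum_{k\ge0}\ \sum_{D\subseteq\mathcal J}\sin^{2k}\theta\cdot U_{k,D}\otimes Y_D,\qquad\text{where}\quad Y|0\rangle=\sin\theta\cos\theta\,|1\rangle.\tag{5}$$

**Claim 15.** *Let $U$ be a narrow segment, and let $G$ be the variable associated with its core. For $|\operatorname{Im}\theta|\le1/2$,*
$$\|\widehat U(\theta)\|\le(2^MG)^{2|\operatorname{Im}\theta|}.$$

*Proof.* Tensoring with an identity does not change the norm, so we may replace $U$ by its core $W$. In the strip, $\|Q\|\le\cosh1$ and $|\sin\theta|^2\le\cosh^2(1/2)$. Hence $\|Y\|\le2\sqrt2$ and $|\sin\theta|^2\le4$.

Let $\nu=|1\rangle\langle1|$. Since $\langle0|Y|0\rangle=0$, we have $Y=\nu Y+(I-\nu)Y\nu$. Expanding this on every qubit of $D$ gives
$$Y_D=\sum_{D=F\sqcup H}\nu_F\,X_{F,H}\,\nu_H,\qquad\|X_{F,H}\|\le\|Y\|^{|D|}.$$
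Let $\phi,\phi'$ be unit vectors fixed by $\Pi$. The operator $\sum_{H\subseteq\mathcal J}\nu_H$ has eigenvalue $2^{|B|}$ on $|B\rangle$, so $\sum_H\|\nu_H\phi\|^2\le2^M$, and likewise for $\phi'$. By Cauchy–Schwarz,
$$\begin{aligned}\Big|\Big\langle\phi',\sum_{|D|=d}(W_{k,D}\otimes Y_D)\,\phi\Big\rangle\Big|&\le\|Y\|^d\sum_{|F\sqcup H|=d}\|W_{k,F\sqcup H}\|\,\|\nu_F\phi'\|\,\|\nu_H\phi\|\\&\le\|Y\|^d\,\big(2^dh_{k,d}^2\big)^{1/2}\,2^M\ \le\ 2^M4^d\,h_{k,d}.\end{aligned}$$
Summing over $k$ and $d$ in (5) shows that $\|\widehat W(\theta)\|\le2^MG$ throughout the strip.

On the real axis the norm is at most 1, by (L2). The claim follows from Hadamard's three-lines theorem, applied to $\langle\phi',\widehat W(\theta)\phi\rangle$ in each half of the strip. ∎

### 6.3 Extracting the coefficients

*Proof of Lemma 11.* For part (a), set $M=2k+d$. Let $\iota$ append the state $|\emptyset\rangle$, and let $\Pi_d$ project onto the states $|B\rangle$ with $|B|=d$. Substitute $\theta=\arcsin z$. By (5),
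$$(1-z^2)^{-d/2}\,\Pi_d\,\widetilde U(\theta)\,\iota=\sum_{\ell\ge0}z^{2\ell+d}\sum_{|D|=d}U_{\ell,D}\otimes|D\rangle .$$
The coefficient of $z^M$ is $L=\sum_{|D|=d}U_{k,D}\otimes|D\rangle$. The quantity we want to bound is $\mathbb E\|L\|^2$.

By (L1), $\widetilde U=\widetilde U_p\cdots\widetilde U_1$. By (L3), every term of this product that starts at $|\emptyset\rangle$ and passes through a state with $|B|>M$ vanishes to order more than $M$. Hence $L$ is also the coefficient of $z^M$ in
$$v(z)=(1-z^2)^{-d/2}\,\Pi_d\,\widehat U_p(\theta)\cdots\widehat U_1(\theta)\,\iota .$$

Let $r=\gamma/(8p)$. On the circle $|z|=r$ we have $|\theta|\le2r\le1/2$ and $|1-z^2|^{-1/2}\le2$. Let $G_\ell$ be the variable associated with the core of $U_\ell$. Cauchy's estimate and Claim 15 give
$$\|L\|\le(2/r)^M\prod_{\ell=1}^p\big(2^MG_\ell\big)^{4r}.$$
Since $4rp\le1$, Hölder's inequality and Claim 13 yield
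$$\mathbb E\prod_\ell G_\ell^{8r}\le\prod_\ell\big(\mathbb E\,G_\ell^2\big)^{4r}\le2^{\gamma m}.$$
Therefore
$$\mathbb E\|L\|^2\le(16p/\gamma)^{2M}\,2^{\gamma M}\,2^{\gamma m}\le2^{\gamma m}\big(2^9p^2/\gamma^2\big)^M .$$

For part (b), note that taking adjoints replaces every $\Psi_{k,k',d}$ by its complex conjugate and preserves narrowness. We may thus assume that the domain of $W$ has dimension at most $2^S\le2^{m/8}$. Part (a) with $\gamma=1/8$ then gives
$$\mathbb E\,h_{k,d}^2=\mathbb E\operatorname{tr}\sum_{|D|=d}W_{k,D}^\dagger W_{k,D}\le2^{m/4}\,(2^{15}p^2)^{2k+d}.$$
By Cauchy–Schwarz, $|\Gamma_{k,k',d}|\le2^{m/4}(2^{15}p^2)^{k+k'+d}$. The second identity in (3), together with (4), yields
$$|\Psi_{k,k',d}(W,a)|\le2^j\cdot2^{m/4}(2^{15}p^2)^j=2^{m/4}(2^{16}p^2)^j.\qquad∎$$

## References

[Aar05] S. Aaronson. Limitations of quantum advice and one-way communication. *Theory of Computing* 1, 2005.

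[Aar21] S. Aaronson. Open problems related to quantum query complexity. arXiv:2109.06917.

[AS04] S. Aaronson and Y. Shi. Quantum lower bounds for the collision and the element distinctness problems. *J. ACM* 51, 2004.

[Amb07] A. Ambainis. Quantum walk algorithm for element distinctness. *SIAM J. Comput.* 37, 2007.

[BBC+01] R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM* 48, 2001.

[BDH+05] H. Buhrman, C. Dürr, M. Heiligman, P. Høyer, F. Magniez, M. Santha, and R. de Wolf. Quantum algorithms for element distinctness. *SIAM J. Comput.* 34, 2005. arXiv:quant-ph/0007016.

[BFK+81] A. Borodin, M. Fischer, D. Kirkpatrick, N. Lynch, and M. Tompa. A time-space tradeoff for sorting on non-oblivious machines. *J. Comput. Syst. Sci.* 22, 1981.

[BFM+87] A. Borodin, F. Fich, F. Meyer auf der Heide, E. Upfal, and A. Wigderson. A time-space tradeoff for element distinctness. *SIAM J. Comput.* 16, 1987.

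[GJX26] M. Gao, Z. Ji, and Z. Xie. Quantum query advantage requires space. arXiv:2609.29497.

[Gro96] L. Grover. A fast quantum mechanical algorithm for database search. *STOC*, 1996.

[HHL26] Z. Hao, Z. Huang, and Q. Liu. On the need for (quantum) memory with short outputs. arXiv:2602.23763.

[HM23] Y. Hamoudi and F. Magniez. Quantum time-space tradeoff for finding multiple collision pairs. *ACM Trans. Comput. Theory* 15, 2023.

[HvMM23] I. Hu, D. van Melkebeek, and A. Morgan. Lower bound techniques in the comparison-query model and inversion minimization on trees. arXiv:2211.12441. Preliminary version in *SODA*, 2023.

[KŠW07] H. Klauck, R. Špalek, and R. de Wolf. Quantum and classical strong direct product theorems and optimal time-space tradeoffs. *SIAM J. Comput.* 36, 2007.

[LP17] G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

[MZ26] F. Magniez and S. Zur. Tight time-space lower bounds for collision finding and element distinctness under label symmetry. arXiv:2609.10808.

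[PR98] J. Pagter and T. Rauhe. Optimal time-space trade-offs for sorting. *FOCS*, 1998.

[Riv90] T. Rivlin. *Chebyshev Polynomials.* Wiley, second ed., 1990.

[Yao94] A. Yao. Near-optimal time-space tradeoff for element distinctness. *SIAM J. Comput.* 23, 1994.

[Zha12] M. Zhandry. Secure identity-based encryption in the quantum random oracle model. *CRYPTO*, 2012.

[Zha19] M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. *CRYPTO*, 2019.
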